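\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem*{remark*}{Remark}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Cb}{\overline{C}}
\newcommand{\var}{\operatorname{var}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[]{Hilbert domains quasi-isometric to symmetric spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C60; Secondary 52A20, 53C24, 51E24}

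\begin{abstract}
If a Hilbert domain is quasi-isometric to an irreducible symmetric space of rank at least two, then it is projectively equivalent to a domain of positive definite Hermitian matrices. No group is assumed to act on the domain.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{Hilbert domain} we mean a non-empty bounded open convex set $\Omega\subseteq\RR^m$ equipped with the following distance. If the line through two distinct points $p,q\in\Omega$ meets $\partial\Omega$ at $a$ and $b$, with $a,p,q,b$ in this order, then
$$
d_\Omega(p,q):=\frac12\ln\frac{|q-a|\,|p-b|}{|p-a|\,|q-b|}.
$$
This \emph{Hilbert metric} is proper, geodesic and projectively invariant. A general reference is \cite{PT14}.

\medskip

An ellipsoid gives hyperbolic space, and a simplex gives a normed space. A third family of examples consists of the domains $\Omega_r(\KK)$ of positive definite Hermitian matrices of size $r+1$ and trace one. Here $r\geq2$, and $\KK$ denotes the reals, the complex numbers, the quaternions or, when $r=2$, the octonions. The domain $\Omega_r(\KK)$ is homogeneous, and it is Lipschitz equivalent to the symmetric space $X_r(\KK)$ of rank $r$ given respectively by
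\begin{gather*}
\mathrm{SL}_{r+1}(\RR)/\mathrm{SO}(r+1),\qquad \mathrm{SL}_{r+1}(\mathbf C)/\mathrm{SU}(r+1),\\
\mathrm{SL}_{r+1}(\mathbf H)/\mathrm{Sp}(r+1),\qquad \mathrm E_{6(-26)}/\mathrm F_4 .
\end{gather*}

How much of a convex set can be recovered from its large-scale geometry? Here is what is known for each of the three families.

\begin{theorem}[\cite{CV08}; \cite{Ber09,Ver14} for the converse]\label{thm:flat}
A Hilbert domain that is quasi-isometric to a finite-dimensional normed space is the interior of a polytope, and conversely.
\end{theorem}

\begin{theorem}[\cite{CV04}]\label{thm:rankone}
A Hilbert domain whose boundary is smooth with positive curvature is Lipschitz equivalent to hyperbolic space.
\end{theorem}

\begin{theorem}[\cite{Zim23}]\label{thm:zimmer}
Let $\Omega$ be an irreducible Hilbert domain on which a discrete group of projective transformations acts cocompactly. If any two points of $\Omega$ lie in a properly embedded simplex of dimension at least two, then $\Omega$ is projectively equivalent to some $\Omega_r(\KK)$.
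\end{theorem}

Thus the first two geometries are shared, up to quasi-isometry, by many convex sets; see also \cite{Ben06} for the hyperbolic case. For the third one, Theorem~\ref{thm:zimmer} and the earlier work of Benoist \cite{Ben03} give rigidity, but they rely on a cocompact group of projective transformations.

This leaves two questions, which to our knowledge have remained open. Can $\Omega_r(\KK)$ be deformed within its quasi-isometry class, as the ellipsoid and the simplex can? And can the other irreducible symmetric spaces of higher rank, such as the Siegel spaces, be realized by Hilbert domains up to quasi-isometry? We use the word in its usual two-sided sense.

\begin{definition}
A map $\varphi$ between metric spaces is a \emph{quasi-isometry} if there are $A\geq1$ and $B\geq0$ such that
$$
A^{-1}d(x,y)-B\leq d(\varphi(x),\varphi(y))\leq A\,d(x,y)+B
$$
for all $x,y$, and every point of the target lies within distance $B$ of the image.
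\end{definition}

The answer to both questions is no.

\begin{theorem}\label{thm:main}
Let $X$ be an irreducible symmetric space of non-compact type and of rank $r\geq2$. If a Hilbert domain $\Omega$ is quasi-isometric to $X$, then there is $\KK$ such that $\Omega$ is projectively equivalent to $\Omega_r(\KK)$ and $X$ is homothetic to $X_r(\KK)$.
\end{theorem}

\begin{corollary}\label{cor:main}
For $r\geq2$, every quasi-isometry from $\Omega_r(\KK)$ to a Hilbert domain is at bounded distance from an isometry.
\end{corollary}

Theorem~\ref{thm:rankone} shows that the rank assumption is needed. So is irreducibility: the Hilbert metric of a product of two domains is Lipschitz equivalent to the product metric \cite{Ver15}, so that any product of two smooth positively curved ovals is quasi-isometric to a product of hyperbolic planes.

\section{Proof of Theorem \ref{thm:main}}

Proposition~\ref{prop:key} below resembles the idea that Colbois and Verovic \cite{CV08}, following Foertsch and Karlsson \cite{FK05}, used for Theorem~\ref{thm:flat}. By an estimate of Karlsson and Noskov \cite{KN02}, boundary points that see each other through $\Omega$ give rays that diverge linearly. After rescaling, only boundedly many such rays fit into the target, and a maximal family of boundary points then controls the whole boundary.

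A symmetric space has room for infinitely many divergent rays. We use boundary points separated by supporting hyperplanes, the cubes that these points span, and a bound on dimension. Maximal families will again control everything (Lemmas~\ref{lem:chart} and~\ref{lem:frame}).

The use of asymptotic cones, and the way we return from them in Lemma~\ref{lem:morse}, follow Kleiner and Leeb \cite{KL97}. The hulls below are those of tropical convexity \cite{DS04}, and lattices with an action of $\RR$ were used in a related setting by Haettel \cite{Hae24}. Asymptotic cones of Hilbert domains are studied in \cite{FP25}. For domains with a cocompact group, a slimness property close in spirit to Proposition~\ref{prop:key} is proved in \cite{IR26}.

\medskip

We need the following facts. A \emph{wall} of a maximal flat is an affine hyperplane parallel to the kernel of a root.

\begin{theorem}[\cite{KL97}, Section~5.2; \cite{Kra11}, Theorem~B and Section~6]\label{thm:building}
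Let $\Delta$ be an asymptotic cone of $X$, for any base points and any scales tending to infinity, and let $F\subseteq\Delta$ be an ultralimit of maximal flats. Then $\Delta$ is a Euclidean building, $F$ is an apartment, and the following hold.
\begin{enumerate}
\item[(i)] The covering dimension of $\Delta$ is $r$.
\item[(ii)] For every $y\in F$ there is a $1$-Lipschitz retraction $\Delta\to F$ for which $y$ is the only preimage of $y$.
\item[(iii)] Every wall $H$ of $F$ bounds a flat half-space $F^+\subseteq\Delta$ of dimension $r$ with $F^+\cap F=H$.
\end{enumerate}
\end{theorem}

Let $C\subseteq V:=\RR^{m+1}$ be the open cone over $\Omega$, and let $C^*$ be the cone of linear forms that are non-negative on $C$. Write $\xi\leq\xi'$ if $\xi'-\xi\in\Cb$. For $x,y\in C$ put
$$
f(x,y):=\ln\min\{t \mid x\leq ty\}=\ln\max_{\psi\in C^*\setminus\{0\}}\frac{\psi(x)}{\psi(y)},
$$
so that $2d_\Omega(x,y)=f(x,y)+f(y,x)$. Fix a map $\varphi:X\to C$ whose projection to $\Omega$ is a quasi-isometry, and a non-principal ultrafilter $\omega$. For a vector $h$, let $\max h$ be its largest coordinate, and set $\var h:=\max h+\max(-h)$.

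\medskip

The key result is the following bound.

\begin{proposition}\label{prop:key}
There is $D>1$ for which one cannot find $r+2$ pairs $(\xi_a,\psi_a)\in\Cb\times C^*$ with $\psi_a(\xi_a)=1$ for all $a$ and $\psi_a(\xi_b)\leq1/D$ for all $a\neq b$.
\end{proposition}

\begin{proof}
Otherwise such pairs exist with $D=e^{t_k}$ and $t_k\to\infty$. After a perturbation we may assume that the $\xi_a$ lie in $C$. For $h\in[0,1]^{r+2}$ put $u_k(h):=\sum_a e^{t_kh_a}\xi_a$. Then
$$
e^{t_kh_a}\leq\psi_a(u_k(h))\leq(r+2)e^{t_kh_a},
$$
and hence
$$
\big|f(u_k(h),u_k(h'))-t_k\max(h-h')\big|\leq\ln(r+2).
$$
So the asymptotic cone of $\Omega$ with base points $u_k(0)$ and scales $t_k$ contains a ball of dimension $r+1$. This cone is homeomorphic to an asymptotic cone of $X$, which contradicts Theorem~\ref{thm:building}(i).
\end{proof}

\subsection*{Charts}

A \emph{Funk space} is a set $L$ with an action $(x,s)\mapsto x+s$ of $\RR$ and a real function $f$ on $L\times L$ such that
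$$
f(x,x)=0,\quad f(x,z)\leq f(x,y)+f(y,z),\quad f(x+s,y+t)=f(x,y)+s-t,
$$
and such that $d(x,y):=f(x,y)+f(y,x)$ is a distance on $L/\RR$. We write $x\leq y$ if $f(x,y)\leq0$, and $x<y$ if $f(x,y)<0$. Isomorphisms preserve $f$ and the action. Invariant subsets and equivariant maps keep their names when we pass to $L/\RR$.

The model is $E:=\RR^{\{0,\dots,r\}}$ with $f(h,h')=\max(h-h')$, on which $\RR$ acts by adding multiples of $\one=(1,\dots,1)$. We identify $E/\RR$ with $E_0:=\{h\mid\sum h_i=0\}$. The sets $\{h_i-h_j=c\}$, $i\neq j$, are called \emph{standard hyperplanes}.

A \emph{crown} is a family of pairs $(x_a,z_a)$ with $f(x_a,z_a)\geq0$, and $x_a<z_b$ for $a\neq b$. We call $L$ \emph{narrow} if it has no crown of $r+2$ pairs. A \emph{chart} is a crown $(x_i,z_i)_{0\leq i\leq r}$ with $f(x_i,z_i)=0$ for all $i$. For a chart we put
$$
\theta:=\min_{i\neq j}\,(-f(x_i,z_j))>0,\qquad \alpha_i(y):=f(y,z_i),\qquad \beta_i(y):=-f(x_i,y),
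$$
$$
O:=\{y\in L\mid \var\alpha(y)<\theta\},\qquad \Gamma:=\{y\in O\mid\alpha(y)=\beta(y)\}.
$$
By the triangle inequality, $\beta_i\leq\alpha_i$, and both $\alpha_i(y)-\alpha_i(y')$ and $\beta_i(y)-\beta_i(y')$ are at most $f(y,y')$.

\begin{lemma}\label{lem:chart}
Consider a chart in a narrow Funk space $L$.
\begin{enumerate}
\item[(a)] If $\var\alpha(y)<\theta$ or $\var\beta(y')<\theta$, then
$$f(y,y')\leq M:=\max(\alpha(y)-\beta(y')),$$
with equality if this maximum is attained at only one index.
\item[(b)] If $y\in\Gamma$ and $z\in L$, then $f(y,z)=\max(\alpha(y)-\beta(z))$ and $f(z,y)=\max(\alpha(z)-\alpha(y))$. In particular $\alpha$ is an isomorphism from $\Gamma$ onto its image.
\item[(c)] The image under $\alpha$ of a separable subset of $(O\setminus\Gamma)/\RR$ lies in a countable union of standard hyperplanes.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Shifting $y'$ changes $f(y,y')$ and $M$ by the same amount. So if $f(y,y')>M$, we may assume $f(y,y')\geq0>M$. Choose $h$ with $\alpha_i(y)<h_i<\beta_i(y')$ for all $i$ and $\var h<\theta$. The pairs $(x_i+h_i,z_i+h_i)$ and $(y,y')$ form a crown of $r+2$ pairs, which is impossible.

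Suppose now that the maximum is attained only at $k$ and that $f(y,y')<M$. We may assume $f(y,y')<0<M$, with $M$ as small as we like. For $i\neq k$ choose $h_i$ with $\alpha_i(y)<h_i<\beta_i(y')$. Take it very close to $\alpha_i(y)$ if $\var\alpha(y)<\theta$, and very close to $\beta_i(y')$ otherwise. Then the pairs
$$
(x_i+h_i,\,z_i+h_i)\ \ (i\neq k),\qquad (y,\,z_k+\alpha_k(y)),\qquad (x_k+\beta_k(y'),\,y')
$$
again form a crown of $r+2$ pairs.

(b) The upper bounds are given by (a), and the lower bounds by the inequalities preceding the lemma.

(c) Let $y'\in O\setminus\Gamma$, so that $\max(\alpha(y')-\beta(y'))>0$. Lift a nearby point of $L/\RR$ to $y\in O$ with $f(y,y')=0$. Then $M>0$, so by (a) the maximum is attained twice. Hence $\alpha(y)$ lies in one of the hyperplanes $\{h_i-h_j=\beta_i(y')-\beta_j(y')\}$. Countably many such neighborhoods cover a separable set.
\end{proof}

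Let a copy of $E_0$ be topologically embedded in $L/\RR$. We say that a subset $U$ of it is \emph{linear}, with \emph{ratio} $\lambda\neq0$, if there is a lift $y\mapsto\hat y$ of $U$ to $L$ with
$$
f(\hat y,\hat z)=\max(\lambda(y-z))\qquad\text{for all } y,z\in U.
$$
Then $\hat y+s\mapsto\lambda y+s$ identifies the preimage of $U$ with a subset of $E$. Since $r\geq2$, the function $\max(\lambda v)-\max(\lambda'v)$ is linear on $E_0$ only when $\lambda=\lambda'$. So if $U$ is open and non-empty, its ratio is unique, and the lift is unique up to a constant.

\begin{lemma}\label{lem:local}
Let $L$ be narrow.
\begin{enumerate}
\item[(a)] Let $S\subseteq L$ be isomorphic to an $\RR$-invariant convex subset of $E$ with non-empty interior, and let $z\in L$. In the coordinates $h$ of $S$ we have $f(h,z)=\max_i(h_i-c_i)$ and $-f(z,h)=\min_i(h_i+c'_i)$ for some constants $c_i,c'_i\in(-\infty,+\infty]$.
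\item[(b)] A convex open set $U$ that is locally linear is linear.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $h^0$ be an interior point of $S$, and let $(e_i)$ be the canonical basis of $E$. For small $\varepsilon>0$, the points $x_i=h^0+\varepsilon(e_i-\one)$ and $z_i=h^0-\varepsilon(e_i-\one)$ form a chart with $\theta=\varepsilon$, and $\alpha(h)=\beta(h)=h-h^0$ when $\var(h-h^0)<\varepsilon$. By Lemma~\ref{lem:chart}(b), the formulas hold near $h^0$. So $f(\cdot,z)$ is convex on $S$ and is the supremum of its local affine pieces. Two pieces with the same slope coincide, which gives the first formula. The second is proved in the same way.

(b) By uniqueness, the local ratios agree and the local lifts patch to a lift on $U$. Subdividing the segment $[z,y]$ gives $f(\hat y,\hat z)\leq\max(\lambda(y-z))$. By (a), the function $f(\cdot,\hat z)$ is convex along the lifted segment, and it has the required value near $\hat z$. This gives the opposite inequality.
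\end{proof}

\begin{lemma}\label{lem:glue}
Let a narrow Funk space $L$ be the union of $S$ and $S'$. Suppose that there are isomorphisms $a:S\to\{\nu\geq0\}$ and $b:S'\to\{\nu'\geq0\}$ onto half-spaces of $E$, where $\nu,\nu'$ are non-zero linear forms vanishing on $\one$. Suppose that $H:=S\cap S'$ corresponds to the boundary of both half-spaces, and that $b\circ a^{-1}$ is linear on $\ker\nu$. Then $L$ is isomorphic to $E$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:local}(a), there are functions $\mu_i:L\to(-\infty,+\infty]$ with
\begin{equation}\label{eq:mu}
f(y,z)=\max_i\,(a_i(y)-\mu_i(z))\qquad(y\in S,\ z\in L).
\end{equation}
Call $i$ \emph{free} if some coefficient $\nu_j$ with $j\neq i$ is negative. In that case $\{\nu\geq0\}$ contains a vector $v$ whose $i$-th coordinate is larger than all the others, and
$$
\mu_i(z)=\lim_{T\to+\infty}\big(Tv_i-f(a^{-1}(Tv),z)\big).
$$
Hence $\mu_i$ is finite, equals $a_i$ on $S$, and satisfies $\mu_i(y)-\mu_i(z)\leq f(y,z)$ on $L$. By Lemma~\ref{lem:local}(a) and a passage to the limit, $\mu_i=\min_j(b_j+c_j)$ on $S'$ for some constants $c_j$. On $H$ this function is the linear form $a_i$. Therefore $c_j$ can be finite only if $b_j=a_i$ on $H$, and the least $c_j$ is $0$.

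\smallskip
\emph{Case 1: $\nu$ or $\nu'$ has two non-zero coefficients of the same sign.} We may exchange $S$ and $S'$. We may also replace $f(y,z)$ by $f(z,y)$, reversing the action of $\RR$ and the signs of all coordinates. So we may assume that $\nu$ has two negative coefficients. Then all indices are free, and the $a_i$ are distinct on $H$. After renumbering the $b_j$, we get $a=b$ on $H$ and $\mu=b$ on $S'$, and we may take $\nu'=\pm\nu$.

Suppose $\nu'=\nu$, and pick $y\in S\setminus H$ and $z\in S'$ with $a(y)=b(z)$. Then $f(y,z)=0$ by \eqref{eq:mu}, and $f(z,y)=0$ by symmetry, which is absurd. So $\nu'=-\nu$, and $\mu:L\to E$ is a bijection with $\max(\mu(y)-\mu(z))\leq f(y,z)$. Cutting the segment from $y$ to $z$ at $H$ gives the opposite inequality.

\smallskip
In the remaining cases we may take $S=\{a_0\geq a_1\}$, and $\nu'$ is also a difference of two coordinates. All indices $i\neq1$ are free. So the restrictions of the $b_j$ to $H$ are exactly $a_0,a_2,\dots,a_r$, with one of them repeated.

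\smallskip
\emph{Case 2: the repeated form is not $a_0$.} Then $L$ has coordinates $(s,s',t,t',w)$ with $w\in\RR^{r-2}$, in which $S=\{s\geq s',\,t=t'\}$ and $S'=\{s=s',\,t\geq t'\}$. On each piece, $f$ is the largest difference of coordinates. Consider the pairs
$$
\begin{array}{ll}
x^1=(1,-2,-2,-2,-2),&z^1=(1,1,2,2,2),\\
x^2=(0,0,-2,-2,-2),&z^2=(2,0,2,2,2),\\
x^3=(-2,-2,1,-2,-2),&z^3=(2,2,1,1,2),\\
x^4=(-2,-2,0,0,-2),&z^4=(2,2,2,0,2),
\end{array}
$$
where the last entry stands for a constant vector. For each coordinate of $w$, add the pair $(x,-x)$, where $x$ has that coordinate equal to $0$ and all the others equal to $-2$.

These $r+2$ pairs form a crown. Indeed, all the required relations can be read in $S$ or in $S'$, except $x^1<z^4$ and $x^3<z^2$. These two are obtained by passing through the points $(1,1,-2,-2,-2)$ and $(-2,-2,1,1,-2)$ of $H$. So this case does not occur.

\smallskip
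\emph{Case 3: $S'=\{b_0\geq b_1\}$ and $a=b$ on $H$.} On $S'$ we have $\mu_k=b_k$ for $k\geq2$, and $\mu_0=\min(b_0+c_0,b_1+c_1)$ with $\min(c_0,c_1)=0$. We claim that $c_1=0$.

If not, fix $0<t<\min(c_1,1)$, and let $y\in S$ and $z\in S'$ both have coordinates $(t,0,\dots,0)$. Then $\mu_0(z)=t$. Also $\mu_1(z)\geq0$, because the origin of $H$ is $\leq z$. So $y\leq z$ by \eqref{eq:mu}. Take the chart in $S$ given by
$$
\begin{array}{ll}
x_0=(t,-2,-2,\dots,-2),&z_0=(t,t,2,\dots,2),\\
x_1=(0,0,-2,\dots,-2),&z_1=(2,0,2,\dots,2),
\end{array}
$$
and, for $k\geq2$, by $x_k=2(e_k-\one)$ and $z_k=-x_k$. We have $\alpha(y)=\beta(y)=0$, hence $\beta(z)\geq0$. The points $x_1$ and $z_i$, $i\neq1$, lie in $H$. Computing in $S'$ gives $\beta_1(z)=0$ and $\alpha_i(z)=0$ for $i\neq1$. Thus $\beta(z)=0$. As $f(z,z)=0$, Lemma~\ref{lem:chart}(a) forces $\alpha_1(z)=0$ as well. Then $z=y$ by Lemma~\ref{lem:chart}(b), a contradiction.

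So $\mu_0=b_1$ on $S'$. Let $\tilde b$ be $b$ with its first two coordinates exchanged. For $y\in S$ and $z\in S'$ we have $a_1(y)-b_0(z)\leq a_0(y)-b_1(z)$, so \eqref{eq:mu} gives $f(y,z)\geq\max(a(y)-\tilde b(z))$. By symmetry, $f(z,y)\geq\max(\tilde b(z)-a(y))$. As in Case~1, the maps $a$ and $\tilde b$ together give an isomorphism onto $E$.
\end{proof}

\subsection*{Flats in the asymptotic cones}

Choose points $o_k\in X$ and scales $t_k\to\infty$. Consider the sequences $(x_k)$ in $C$ for which $f(x_k,\varphi(o_k))$ and $f(\varphi(o_k),x_k)$ are $O(t_k)$, and put
$$
f(x,y):=\lim_\omega f(x_k,y_k)/t_k,\qquad x+s:=(e^{st_k}x_k).
$$
Identifying $x$ and $y$ when $f(x,y)=f(y,x)=0$, we obtain a Funk space $L$. Through $\varphi$ we identify $L/\RR$ with the corresponding asymptotic cone $\Delta$ of $X$. The two metrics are Lipschitz equivalent, with constants depending only on $\varphi$.

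The space $L$ is narrow. Indeed, given a crown, take forms $\psi_{a,k}\in C^*$ realizing $f(x_{a,k},z_{a,k})$, normalized by $\psi_{a,k}(x_{a,k})=1$. Then $\psi_{a,k}(x_{b,k})$ tends to $0$ along $\omega$ for $a\neq b$, and Proposition~\ref{prop:key} applies.

Moreover, $x\vee y:=(x_k+y_k)$ satisfies
$$
f(x\vee y,z)=\max(f(x,z),f(y,z)),
$$
so it is the least upper bound of $x$ and $y$. The \emph{hull} of finitely many points $s_i$ is the set of all $\bigvee_i(s_i+h_i)$ with $h_i\in\RR$. For a chart, the point $u(h):=\bigvee_i(x_i+h_i)$ satisfies $\alpha(u(h))=\beta(u(h))=h$ whenever $\var h<\theta$. So $\alpha:\Gamma\to\{\var<\theta\}$ is an isomorphism, with inverse $u$.

\medskip

Let $F\subseteq\Delta$ be an ultralimit of maximal flats. Our second ingredient is the following.

\begin{proposition}\label{prop:linear}
The root system of $X$ has type $A_r$. If $F$ is identified with $E_0$ by a similarity taking walls to standard hyperplanes, then $F$ is linear.
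\end{proposition}

Call $y\in F$ \emph{regular} if, for some chart, $\Gamma$ contains a neighborhood of $y$ in $F$. Let $Z\subseteq F$ be the closed set of the other points. We first show that $Z$ is small and that $F$ is linear near regular points.

\begin{lemma}\label{lem:cover}
There is $K$, depending only on $\varphi$, with the following property. Triangulate $F$ by simplices of diameter at most $\rho$, and let $y\in F$. For each vertex $v$ within $K\rho$ of $y$, let $s_v\in\Delta$ be within $\rho$ of $v$. Then $y$ lies in the hull of the points $s_v$ attached to the vertices of a single $r$-simplex.
\end{lemma}

\begin{proof}
Fix $o\in L$ and lift the $s_v$ so that $f(s_v,o)=0$. Then $0\leq f(s_v,s_w)\leq d(s_v,s_w)$. In barycentric coordinates, define
$$
\Phi\Big(\sum t_vv\Big):=\bigvee_{t_v>0}(s_v+\ln t_v).
$$
This map is continuous, because a term with very small $t_v$ is dominated by the term $s_w+\ln t_w$ of largest weight. Its value lies between $s_w+\ln t_w$ and $s_w+\ln t_w+\max_v d(s_v,s_w)$. So $\Phi$ moves points of $F$ by at most $K_0\rho$, where $K_0$ depends only on $\varphi$.

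Take $K>K_0+1$, and compose $\Phi$ with the retraction of Theorem~\ref{thm:building}(ii). By Brouwer's theorem, the composition takes the value $y$ on the ball of radius $(K-1)\rho$ about $y$. Hence so does $\Phi$.
\end{proof}

\begin{lemma}\label{lem:degree}
Consider a chart and a set $Y\subseteq O/\RR$ homeomorphic to an open subset of $\RR^r$.
\begin{enumerate}
\item[(a)] Let $B\subseteq Y$ be a closed topological $r$-ball. If $\alpha|_B$ has non-zero degree at $h\notin\alpha(\partial B)$, then $u(h)\in B$.
\item[(b)] Let $Y_0$ be the interior of $Y\cap\Gamma$ in $Y$. Then $\alpha$ maps the frontier of $Y_0$ in $Y$ into a countable union of standard hyperplanes.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:chart}(c), a countable union $N$ of standard hyperplanes contains $\alpha(Y\setminus\Gamma)$. A point $h'\notin N$ has at most one preimage in $Y$, namely $u(h')$.

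(a) All $h'$ near $h$ have a preimage in $B$. So $u(h')\in B$ for a dense set of them, and hence for $h$.

(b) Let $w$ be in the frontier of $Y_0$, and suppose $\alpha(w)\notin N$. Take a ball $B\subseteq Y$ with $w$ in its interior. Then $\alpha(w)\notin\alpha(\partial B)$. By invariance of domain, $\alpha$ is a local homeomorphism on $Y_0$. So there are points $w'\in Y_0$ arbitrarily near $w$ with $\alpha(w')\notin N$, and the degree at $\alpha(w')$ is $\pm1$. By (a), $u$ maps a neighborhood of $\alpha(w)$ into $Y$. Invariance of domain now gives $w\in Y_0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:thin}
The set $Z$ is covered by countably many Lipschitz images of compact subsets of $\RR^{r-1}$.
\end{lemma}

\begin{proof}
Let $P$ be the hull of points $s_0,\dots,s_r$. Put $q(h):=\bigvee_i(s_i+h_i)$ and $b_i(y):=-f(s_i,y)$. Then $q(b(y))=y$ on $P$, and $\var b$ is bounded on $P$. So, modulo $\RR$, the set $P$ is the image of a compact set under the Lipschitz map $q$. Likewise, the hull of $r$ points is a Lipschitz image of a compact subset of $\RR^{r-1}$.

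Call $h$ \emph{essential} if, for every $i$, the point $x_i:=s_i+h_i$ is not $\leq w_i:=\bigvee_{j\neq i}x_j$. Then the pairs $(x_i,\,w_i+f(x_i,w_i))$ form a chart, and its set $\Gamma$ contains $q(h')$ for all $h'$ near $h$. Countably many of these charts suffice to provide such a neighborhood for every essential $h$.

Now apply Lemma~\ref{lem:cover} with $s_v=v$ to a fixed locally finite triangulation of bounded mesh. It shows that $F$ is covered by a locally finite family of such hulls $P$. Hence each $w\in Z$ lies in the closure of the interior of $F\cap P$ in $F$, for some $P$.

If $b(w)$ is not essential, then $w$ is in the hull of $r$ of the vertices. Otherwise a neighborhood of $w$ in $P$ lies in $\Gamma$, for one of our countably many charts. As $w$ is not regular, it belongs to the frontier of $Y_0$ for $Y=F\cap O$. By Lemma~\ref{lem:degree}(b), this frontier is covered by the images under $u$ of countably many standard hyperplanes.
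\end{proof}

In particular, regular points exist.

\begin{lemma}\label{lem:typeA}
The root system of $X$ has type $A_r$, and every regular point of $F$ has a linear neighborhood.
\end{lemma}

\begin{proof}
Let $U\subseteq F\cap\Gamma$ be an open ball. Then $\alpha|_U$ is a bi-Lipschitz map onto an open subset of $E/\RR$. Let $H$ be a wall meeting $U$, let $F_1$ be a closed half of $F$ bounded by $H$, and let $F^+$ be as in Theorem~\ref{thm:building}(iii). For
$$
Y:=(F_1\cup F^+)\cap\alpha^{-1}(\alpha(U))
$$
we have $Y\cap\Gamma=F_1\cap U$, because $\alpha$ is injective on $\Gamma$. By Lemma~\ref{lem:degree}(b), $\alpha(H\cap U)$ lies in countably many standard hyperplanes.

We apply Rademacher's theorem, Lebesgue's density theorem in each wall, and Fubini's theorem. It follows that at almost every point of $U$ the differential of $\alpha$ is invertible and maps the kernel of every root to a standard hyperplane. There are $r(r+1)/2$ standard hyperplanes through the origin. An irreducible root system of rank $r$ has at least that many reflecting hyperplanes, with equality only in type $A_r$. This proves the first claim.

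Identify $F$ with $E_0$. A linear automorphism of $E_0$ permuting the standard hyperplanes through the origin permutes the edges of the complete graph on $\{0,\dots,r\}$ and preserves its triangles. It is therefore a scalar multiple of a permutation of the coordinates.

So the differential of $\alpha$ is almost everywhere a similarity, that is, $\alpha|_U$ is $1$-quasiconformal. Such a map is smooth, by Weyl's lemma if $r=2$ and by the Liouville theorem of Gehring and Reshetnyak if $r\geq3$ (see \cite[Chapter~5]{IM01}). The permutation is then constant on $U$, and after renumbering the chart we have $d\alpha=\lambda(y)\,\mathrm{Id}$. Since $r\geq2$, the symmetry of second derivatives makes $\lambda$ constant. By Lemma~\ref{lem:chart}(b), $U$ is linear.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
By Lemmas~\ref{lem:typeA} and~\ref{lem:local}(b), it suffices to prove that $Z$ is empty. Suppose it is not.

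By Lemma~\ref{lem:thin} and Baire's theorem, a non-empty relatively open subset of $Z$ is $(r-1)$-rectifiable with finite Hausdorff measure $\cH^{r-1}$. So there are a point of $Z$, which we take as origin, and a linear hyperplane $H$ such that
\begin{equation}\label{eq:tangent}
\cH^{r-1}(t^{-1}Z\cap B)\longrightarrow0\quad\text{as }t\to0
\end{equation}
for every compact set $B$ disjoint from $H$. Indeed, this is trivial if the subset has measure zero, and otherwise we take an approximate tangent plane \cite[Theorem~2.83]{AFP00}.

Fix $o\in L$, let $s:F\to L$ be the lift with $f(s(y),o)=0$, and put
$$
f_t(y,z):=f(s(ty),s(tz))/t.
$$
These functions are uniformly Lipschitz, so they converge locally uniformly to some $f_0$ along a sequence $t\to0$. The limit makes $L_0:=F\times\RR$ a Funk space, whose distance is Lipschitz equivalent to the Euclidean one. This space is narrow, because the inequalities defining a crown become strict when the $z_a$ are lowered slightly.

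\smallskip
\emph{Every open ball $B$ whose closure misses $H$ is linear in $L_0$.} Call a pair $(y,z)\in B^2$ \emph{good} if $[y,z]$ misses $t^{-1}Z$. For a fixed vector $v$, the set of $y$ for which $(y,y+v)\in B^2$ is not good has measure at most a constant times $|v|\,\cH^{r-1}(t^{-1}Z\cap B)$. By \eqref{eq:tangent}, the measure of the pairs that are not good tends to $0$.

By Lemmas~\ref{lem:typeA} and~\ref{lem:local}(b), the segment of a good pair has a neighborhood that is linear for $f_t$. In particular, the local ratio is the same at both ends. So it takes a single value $\lambda_t$ outside a subset of $B$ whose measure tends to $0$. The numbers $|\lambda_t|$ are bounded away from $0$ and $\infty$, and we may assume $\lambda_t\to\lambda\neq0$.

Put $\Phi_t(y,z):=f_t(y,z)-\max(\lambda_t(y-z))$. Suppose that $(y,z)$ and $(y,z')$ are good and that the ratio at $y$ is $\lambda_t$. By uniqueness of the linear lift near $y$, the function $\Phi_t(\cdot,z)-\Phi_t(\cdot,z')$ is constant near $y$. Its gradient, which is uniformly bounded, thus tends to $0$ in $L^1(B^3)$. So the limit $\Phi_0(y,z)-\Phi_0(y,z')$ does not depend on $y$. As $\Phi_0(y,y)=0$, we get $\Phi_0(y,z)=c(y)-c(z)$ for some function $c$. This means that $B$ is linear.

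\smallskip
By Lemma~\ref{lem:local}(b) and continuity, the two closed half-spaces bounded by $H$ are linear in $L_0$. On $H$, their lifts differ by a function whose increments are invariant under translation. This function is affine, and we may normalize it to be linear. Lemma~\ref{lem:glue} now shows that $L_0$ is isomorphic to $E$.

Identify $L_0$ with $E$, the origin of $F$ going to $0$. The points $x_i=e_i-\one$ and $z_i=\one-e_i$ form a chart with $\theta=1$, whose map $\alpha$ is the identity on the ball $B:=\{\var\leq1/2\}$. For small $t$, after slight shifts of the $z_i$, the same points form a chart for $f_t$, and thus give a chart of $L$. Its constant $\theta$ is close to $1$ and its map $\alpha$ is uniformly close to the identity on $B$, when both are computed with $f_t$.

By Lemma~\ref{lem:degree}(a), $u$ maps $\{\var\leq1/4\}$ into $B$. Since $\alpha\circ u$ is the identity, $u$ is close to the identity there. By Brouwer's theorem, its image contains a neighborhood of the origin in $F$. So the origin is regular, a contradiction.
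\end{proof}

\subsection*{The faces of the cone}

We now return from the asymptotic cones to $C$. A \emph{frame} is a family $(p_i,\ell_i)_{0\leq i\leq r}$ in $\Cb\times C^*$ with $\ell_i(p_j)=\delta_{ij}$.

\begin{lemma}\label{lem:frame}
For every frame and every $\xi\in\Cb$,
\begin{equation}\label{eq:frame}
\xi\leq D^2\sum_i\ell_i(\xi)\,p_i .
\end{equation}
Moreover, each $p_i$ spans an extreme ray of $\Cb$.
\end{lemma}

\begin{proof}
If \eqref{eq:frame} fails, some $\psi\in C^*$ satisfies $\psi(\xi)=1>D^2\sum_i\ell_i(\xi)\psi(p_i)$. Choose $t_i>0$ with $t_i\psi(p_i)\leq1/D$ and $\ell_i(\xi)/t_i\leq1/D$. The pairs $(t_ip_i,\ell_i/t_i)$ and $(\xi,\psi)$ contradict Proposition~\ref{prop:key}.

Let $\xi\neq0$ lie in the face generated by $p_i$. Then $\ell_j(\xi)=0$ for $j\neq i$, so $\ell_i(\xi)>0$ by \eqref{eq:frame}. Replacing $p_i$ by $\xi/\ell_i(\xi)$ gives another frame, whence $p_i\leq D^2\xi/\ell_i(\xi)$. So every non-zero vector of this face generates it, and the face is a ray.
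\end{proof}

\begin{lemma}\label{lem:morse}
There are $\eta,D_1>0$ with the following property. Let $S\subseteq\Omega$ be convex, and let $B$ be a ball with center $y_0$ and radius $R$ in a maximal flat of $X$. If $\delta(y):=d_\Omega(\varphi(y),S)\leq\eta R$ on $B$, then $\delta(y_0)\leq D_1$.
\end{lemma}

\begin{proof}
Fix $\eta$, and suppose that there is a sequence of such data with $\delta(y_0)\to\infty$. Choose $y\in B$ at which $\delta(y)-4\eta|y-y_0|$ is within $1$ of its supremum. Then $t:=\delta(y)\geq\delta(y_0)-1$ tends to infinity. Both $|y-y_0|$ and $t/(4\eta)$ are at most $R/4$, and $\delta\leq2t+1$ on the ball of radius $t/(4\eta)$ about $y$ in the flat.

Pass to the asymptotic cone with base points $y$ and scales $t$. The limit of the convex sets $S$ contains the hull of any finite set of its points, and it does not contain the base point. But it comes within a distance $\rho$, depending only on $\varphi$, of every point of the limit flat within $1/(4\eta)$ of the base point. If $1/(4\eta)>K\rho$, this contradicts Lemma~\ref{lem:cover}.
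\end{proof}

Since $X$ has type $A_r$, its Tits building is the flag complex of a projective space of dimension $r$, all of whose lines have at least three points \cite{Tit74}. Our third ingredient is that this space, or its dual, can be seen on $\partial C$.

\begin{proposition}\label{prop:faces}
There are a projective space $\cP$ of dimension $r$, a bijection $\sigma\mapsto\RR_+p_\sigma$ from the points of $\cP$ onto the extreme rays of $\Cb$, and a form $\ell_\tau\in C^*$ for each hyperplane $\tau$ of $\cP$, such that $\ell_\tau(p_\sigma)=0$ if and only if $\sigma\in\tau$.
\end{proposition}

\begin{proof}
Fix a similarity $\iota_0$ from $E_0$ onto a maximal flat of $X$ that takes standard hyperplanes to walls. Call \emph{marked flats} the maps $g\circ\iota_0$, where $g$ runs over the identity component $G$ of the isometry group of $X$. We also write $e_i$ for the image of $e_i$ in $E_0$. By Proposition~\ref{prop:linear}, every ultralimit of marked flats is linear, with $|\lambda|$ bounded away from $0$.

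\smallskip
\emph{The sign of $\lambda$.} Let $a,b,c$ be the images of $T(e_0+e_1)$, $Te_1$ and $0$ under $\varphi\circ g\circ\iota_0$, and put
$$
\kappa(g,T):=f(a,b)+f(b,c)+f(c,a)-f(b,a)-f(c,b)-f(a,c).
$$
If $T_k\to\infty$, then $\kappa(g_k,T_k)/T_k$ tends along $\omega$ to the ratio of the corresponding limit flat. So $|\kappa(g,T)|\to\infty$ as $T\to\infty$, uniformly in $g$. On the other hand, the local oscillation of $\kappa$ is uniformly bounded, and $G$ is connected. Hence the sign of $\kappa$ is constant for large $T$. Replacing $\iota_0(y)$ by $\iota_0(-y)$ if necessary, we may assume that $\lambda$ is always positive.

\smallskip
\emph{The frame of a marked flat.} For $x\in C$, let $x^*$ be the centroid of the convex body $\{\psi\in C^*\mid\psi(x)=1\}$. Minkowski's inequality for centroids says that $(m+1)x^*-\psi\in C^*$ for all $\psi$ in this body. Hence
\begin{equation}\label{eq:centroid}
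x^*(y)\leq e^{f(y,x)}\leq(m+1)\,x^*(y)\qquad(y\in C).
\end{equation}
Let $\iota$ be a marked flat and $o:=\varphi(\iota(0))$. For integers $T\geq1$, let $\xi_i^T$ and $\psi_i^T$ be the positive multiples of $\varphi(\iota(Te_i))$ and $\varphi(\iota(-Te_i))^*$ with $f(\xi_i^T,o)=0$ and $\psi_i^T(o)=1$. Let $p_i\neq0$ and $\ell_i\neq0$ be their $\omega$-limits.

Use the asymptotic cone with base point $\iota(0)$ and scales $T$. For $i\neq j$, linearity and \eqref{eq:centroid} give
$$
\lim_\omega\frac1T\ln\psi_j^T(\xi_i^T)=\lambda\big(\max(e_i+e_j)-\max e_i-\max e_j\big)=-\lambda,
$$
where the maxima are computed in $E$. So $\ell_j(p_i)=0$.

In the coordinates of the limit flat, the points $\lambda(e_i-\one)$ and $\lambda(\one-e_i)$ form a chart whose set $\Gamma$ contains all $y\in E_0$ with $\var y<1$. These $y$ therefore lie in the hull of the limits of the $\xi_i^T$. Let $S_T\subseteq\Omega$ be the convex hull of the points of $\Omega$ defined by the $\xi_i^T$. It follows that $d_\Omega(\varphi(\iota(y)),S_T)=o(T)$ along $\omega$, uniformly for $\var y\leq T/2$. Applying Lemma~\ref{lem:morse} and passing to the limit, we get
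\begin{equation}\label{eq:near}
d_\Omega\big(\varphi(\iota(y)),\,S(\iota)\cap\Omega\big)\leq D_1\qquad\text{for all }y\in E_0,
\end{equation}
where $S(\iota)\subseteq\overline\Omega$ is the convex hull of the points defined by the $p_i$. In particular $\sum_jp_j\in C$, and so $\ell_i(p_i)>0$. After rescaling, $(p_i,\ell_i)$ is a frame, and the $p_i$ are extreme by Lemma~\ref{lem:frame}.

\smallskip
\emph{Incidence.} Let $\cP$ be the projective space whose points are the endpoints of the rays $T\mapsto\iota(Te_i)$, for all marked flats $\iota$. Its hyperplanes are the endpoints of the rays $T\mapsto\iota(-Te_j)$.

Two sequences in $\Omega$ at bounded distance from each other have limits that generate the same face. In particular, if one limit is extreme, then the two are equal. So the ray $\RR_+p_i$ depends only on the endpoint $\sigma$ of $\iota(Te_i)$, and we choose a vector $p_\sigma$ spanning it. By \eqref{eq:centroid}, the zero set of $\ell_j$ in $\Cb$ depends only on the endpoint $\tau$ of $\iota(-Te_j)$, and we let $\ell_\tau$ be one of these forms.

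Any $\sigma$ and $\tau$ occur in a common marked flat, where they are incident exactly when $i\neq j$. This gives the incidence property. It also shows that distinct points give distinct rays, since hyperplanes separate points.

\smallskip
\emph{Surjectivity.} Let $\xi$ be an extreme point of $\overline\Omega$, and take $y_k\in X$ such that $\varphi(y_k)$ tends to $\xi$ in $\overline\Omega$. Choose marked flats $\iota_k$ through $y_k$ with $\iota_k(0)=\iota_0(0)$. Along a subsequence, $\iota_k$ converges to a marked flat $\iota$, and $S(\iota_k)$ converges to the convex hull $S$ of $r+1$ points of $\overline\Omega$.

By \eqref{eq:near} for the $\iota_k$, we have $\xi\in S$, and the image of $\varphi\circ\iota$ stays at bounded distance from $S\cap\Omega$. So $S$ also contains the $r+1$ distinct extreme points attached to $\iota$. As $S$ contains at most $r+1$ extreme points of $\overline\Omega$, the point $\xi$ is one of them.
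\end{proof}

Every basis of $\cP$, together with the hyperplanes spanned by all but one of its points, now gives a frame after rescaling. For a subspace $U$ of $\cP$, put
$$
C_U:=\{\xi\in\Cb\mid\ell_\tau(\xi)=0\text{ for all }\tau\supseteq U\},
$$
and let $W_U$ be its linear span. This is a face, whose extreme rays are those of the points of $U$. By \eqref{eq:frame}, the sum of the $p_\sigma$ over a basis of $U$ lies in the relative interior of $C_U$. Every face is generated by its extreme rays, so \emph{the faces of $\Cb$ are exactly the $C_U$}.

\subsection*{From faces to automorphisms}

Convex sets with such a face lattice were studied in \cite{LNT09}, where those with a Desarguesian lattice are shown to be homeomorphic to the matrix examples by a face-preserving map. We need a linear equivalence. We obtain it by projecting from a face, a device familiar from characterizations of Veronese varieties such as \cite{SV14}.

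\begin{proposition}\label{prop:symmetric}
The cone $C$ is indecomposable, homogeneous, and self-dual for some inner product.
\end{proposition}

\begin{proof}
Fix a hyperplane $\tau$ of $\cP$. Put $\ell:=\ell_\tau$ and $W:=W_\tau$, and let $\pi:V\to V/W$ be the projection. In Steps 1 and 2, $\Lambda$ is a line of $\cP$ meeting $\tau$ in a single point $\sigma$, and $p:=p_\sigma$.

\smallskip
\emph{Step 1: $W_\Lambda\cap W=\RR p$.} Let $v\in W_\Lambda\cap W$. Choose $\sigma_1\in\Lambda\setminus\{\sigma\}$ and put $p_1:=p_{\sigma_1}$. Choose a complement $\tau'$ of $\sigma$ in $\tau$, and a vector $w$ in the relative interior of $C_{\tau'}$. For small $s>0$, the vector $e:=p+sv$ is non-zero and satisfies $e+p_1\in C_\Lambda$ and $e+w\in C_\tau$. Let $t$ be the least number with $e+tp_1\in C_\Lambda$. Applying $\ell$ gives $t\geq0$.

Suppose $t>0$. Being on the relative boundary of $C_\Lambda$, the vector $e+tp_1$ is a positive multiple of $p_{\sigma'}$ for some $\sigma'\in\Lambda\setminus\{\sigma\}$. The identity
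$$
(e+tp_1)+w=(e+w)+tp_1
$$
shows that $p_1$ belongs to the face of the hyperplane spanned by $\sigma'$ and $\tau'$. This hyperplane meets $\Lambda$ only at $\sigma'$. So $\sigma'=\sigma_1$, and $e$ is a multiple of $p_1$. As $\ell(e)=0$, we get $e=0$, a contradiction. Hence $t=0$, and $e\in C_\Lambda\cap\ker\ell=\RR_+p$.

\smallskip
\emph{Step 2: a linear form $\psi$ on $W_\Lambda$ that is non-negative on $C_\Lambda$ and vanishes at $p$ is a multiple of $\ell$.} Let $\xi,\xi'$ be extreme vectors of $C_\Lambda$ with $\ell(\xi)=\ell(\xi')=1$. Complete $p$ and $\xi$ to a frame by using points of $\tau$. Then \eqref{eq:frame} gives $\xi'\leq cp+D^2\xi$ for some $c$. The difference of the two sides lies in $C_\Lambda$, so $\psi(\xi')\leq D^2\psi(\xi)$.

Now subtract from $\psi$ the multiple of $\ell$ that makes $\inf_\xi\psi(\xi)=0$. The new form satisfies the same hypotheses, hence the same inequality. It therefore vanishes on all extreme rays of $C_\Lambda$.

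\smallskip
\emph{Step 3: an affine structure.} Put $A:=\{z\in V/W\mid\ell(z)=1\}$ and $A_\Lambda:=A\cap\pi(W_\Lambda)$. By Steps 1 and 2, the dual of the convex cone $\pi(C_\Lambda)\subseteq\pi(W_\Lambda)$ is $\RR_+\ell$. So this cone contains $A_\Lambda$. The preimage in $C_\Lambda$ of a point of $A_\Lambda$ is a half-line directed by $p$, and its endpoint is its only extreme vector. Thus the map
$$
\cP\setminus\tau\longrightarrow A,\qquad\sigma'\longmapsto\pi(p_{\sigma'})/\ell(p_{\sigma'})
$$
sends $\Lambda\setminus\tau$ bijectively onto $A_\Lambda$, for every line $\Lambda\not\subseteq\tau$.

Consequently this map is injective. For any subspace $U\not\subseteq\tau$, the image $A_U$ of $U\setminus\tau$ contains the real line through any two of its points, so it is an affine subspace. As the extreme rays span $V$, we have $A_\cP=A$. We identify $\cP\setminus\tau$ with $A$, and write $v(z)$ for the extreme vector with $\pi(v(z))=z$.

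Let $\Lambda\neq\Lambda'$ be two lines that meet $\tau$ only at $\sigma$. We claim that $A_\Lambda$ and $A_{\Lambda'}$ have the same direction. Take $z\in A_{\Lambda'}$ and a non-zero vector $j$ in the direction of $A_\Lambda$. The line $\Lambda''$ of $\cP$ through $z$ and $z+j$ lies in the plane spanned by $\Lambda$ and $\Lambda'$. If $\Lambda''\neq\Lambda'$, it meets $\Lambda$ outside $\tau$. Then $A_\Lambda\cap A_{\Lambda''}$ contains a real line directed by $j$, so that $\Lambda''=\Lambda$, which is absurd. This proves the claim.

Call this common direction $J_\sigma$. Let $\Pi\not\subseteq\tau$ be a plane, and let $\sigma\neq\sigma'$ be points of $\Pi\cap\tau$. Two distinct lines of $\Pi$ meet in exactly one point, so the direction of $A_\Pi$ is $J_\sigma\oplus J_{\sigma'}$.

\smallskip
\emph{Step 4: $v:A\to V$ is a polynomial map of degree at most two.} If $\psi\in V^*$ vanishes at $p_\sigma$, then $\psi\circ v$ is affine on every translate of $J_\sigma$, by Step 1. Take $\Pi$ as above and three distinct points $\sigma,\sigma',\sigma''$ of $\Pi\cap\tau$. If $\psi$ vanishes at two of $p_\sigma,p_{\sigma'},p_{\sigma''}$, then $\psi\circ v$ is separately affine on $A_\Pi$ in two complementary directions. It is thus a polynomial of degree at most two on $A_\Pi$.

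Vectors on three distinct extreme rays are linearly independent, so such forms $\psi$ span $V^*$. Every real line of $A$ lies in some $A_\Pi$. So $v$ has degree at most two on each real line, and hence on $A$.

\smallskip
\emph{Step 5: automorphisms.} The set $v(A)$ spans $V$. Indeed, the relative boundary of a section of $C_\Lambda$ is a sphere with at least three points, so $\RR_+p$ is a limit of the other extreme rays of $C_\Lambda$.

Let $g$ be a homothety of $A$ with ratio $t>0$, or a translation, in which case we put $t=1$. For $\psi\in V^*$, the function $\psi\circ v\circ g-t^2\psi\circ v$ is affine. So it equals $\chi\circ v$ for a form $\chi$ vanishing on $W$. Hence there is a unique linear map $\tilde g$ with $\tilde g\circ v=v\circ g$, and it acts on $W$ as the scalar $t^2$. It permutes the extreme rays, and it depends continuously on $g$. So it belongs to the identity component $\cG$ of the linear automorphism group of $C$.

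Using these maps and the positive scalars, we can send any extreme vector outside $W$ to any other, while fixing $W$ pointwise. This holds for every hyperplane $\tau$.

Every $x\in C$ is a sum of $r+1$ extreme vectors coming from a basis of $\cP$. To see this, subtract a multiple of an extreme vector until a smaller face is reached, and repeat. We have just shown that an element of $\cG$ can replace one term of such a sum by any extreme vector outside the hyperplane spanned by the other terms, while keeping the others. By the exchange property of bases, $\cG$ is transitive on $C$.

\smallskip
\emph{Step 6: self-duality.} If $g$ is the homothety with center $z$ and ratio $t\to0$, then $\tilde g$ tends to the projection $x\mapsto\ell(x)v(z)$. The forms $\ell_\tau$ have no common non-zero null vector $w$. Otherwise a line directed by $w$ through a point of $C$ would meet $\partial C$ at a point where no $\ell_\tau$ vanishes.

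Hence a non-zero $\cG$-invariant subspace contains $v(A)$ for some $\tau$, and equals $V$. So $\cG$ acts irreducibly, and $C$ is indecomposable. A linear map commuting with $\cG$ has $v(z)$ as an eigenvector, so it is a scalar. Therefore $\cG$ is the product of the positive scalars and a connected semisimple group.

By a theorem of Mostow \cite{Mos55}, there is an inner product for which $\cG$ is stable under transposition. Every element of $\cG$ is then the product of a positive definite map and an element of the compact group $\cG\cap\mathrm O(V)$. Averaging gives a point $e\in C$ fixed by this compact group, and $\langle ge,g'e\rangle>0$ for all $g,g'\in\cG$.

So $C$ is contained in the interior of $C^*$, where it is an open orbit of $\cG$. The group $\cG$ preserves Thompson's metric on this connected open cone, and an open orbit of a group of isometries is closed. Thus $C$ is the interior of $C^*$.
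\end{proof}

It remains to recall the classification of these cones, and the rigidity of symmetric spaces.

\begin{theorem}[\cite{FK94}, Chapters~III and~V]\label{thm:classification}
An indecomposable homogeneous self-dual cone is linearly isomorphic to a half-line, to a Lorentz cone, or to the cone over some $\Omega_k(\KK)$ with $k\geq2$.
\end{theorem}

\begin{theorem}[\cite{KL97}, Theorem~1.1.3]\label{thm:KL}
A quasi-isometry between irreducible symmetric spaces of non-compact type and of rank at least two is at bounded distance from a homothety.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:symmetric}, the cone $C$ appears in Theorem~\ref{thm:classification}. The longest chains of non-zero faces of the cones listed there have $1$, $2$ and $k+1$ elements respectively. Those of $\Cb$ have $r+1\geq3$ elements, because its faces are the $C_U$. So $\Omega$ is projectively equivalent to $\Omega_r(\KK)$ for some $\KK$. Then $X$ is quasi-isometric to $X_r(\KK)$, and Theorem~\ref{thm:KL} shows that the two are homothetic.
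\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Theorem~\ref{thm:main} we may assume that the target is $\Omega_r(\KK)$ itself, which we identify with $X_r(\KK)$. By Theorem~\ref{thm:KL}, the map is at bounded distance from a homothety of $X_r(\KK)$, and this is an isometry because the space is homogeneous and not flat. Up to a constant factor, the Hilbert distance is the value of the highest root on the vector-valued distance. It is therefore preserved by every isometry of $X_r(\KK)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP00} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{Ben03} Y. Benoist, Convexes divisibles II, \emph{Duke Math. J.} 120 (2003).

\bibitem{Ben06} Y. Benoist, Convexes hyperboliques et quasiisom\'etries, \emph{Geom. Dedicata} 122 (2006).

\bibitem{Ber09} A. Bernig, Hilbert geometry of polytopes, \emph{Arch. Math.} 92 (2009).

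\bibitem{CV04} B. Colbois, P. Verovic, Hilbert geometry for strictly convex domains, \emph{Geom. Dedicata} 105 (2004).

\bibitem{CV08} B. Colbois, P. Verovic, Hilbert domains quasi-isometric to normed vector spaces, arXiv:0804.1619.

\bibitem{DS04} M. Develin, B. Sturmfels, Tropical convexity, \emph{Doc. Math.} 9 (2004).

\bibitem{FK94} J. Faraut, A. Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford University Press, 1994.

\bibitem{FP25} X. Flamm, A. Parreau, Non-Archimedean Hilbert geometry and degenerations of real Hilbert geometries, arXiv:2503.22671.

\bibitem{FK05} T. Foertsch, A. Karlsson, Hilbert metrics and Minkowski norms, \emph{J. Geom.} 83 (2005).

\bibitem{Hae24} T. Haettel, Lattices, injective metrics and the $K(\pi,1)$ conjecture, \emph{Algebr. Geom. Topol.} 24 (2024).

\bibitem{IR26} M. Islam, G. Rago, Coarse higher medians, symmetric spaces, and convex projective geometry, arXiv:2607.05036.

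\bibitem{IM01} T. Iwaniec, G. Martin, \emph{Geometric function theory and non-linear analysis}, Oxford University Press, 2001.

\bibitem{KN02} A. Karlsson, G. Noskov, The Hilbert metric and Gromov hyperbolicity, \emph{Enseign. Math.} 48 (2002).

\bibitem{KL97} B. Kleiner, B. Leeb, Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings, \emph{Publ. Math. IH\'ES} 86 (1997).

\bibitem{Kra11} L. Kramer, On the local structure and the homology of CAT$(\kappa)$ spaces and euclidean buildings, arXiv:1009.3089.

\bibitem{LNT09} D. Labardini-Fragoso, M. Neumann-Coto, M. Takane, Cones and convex bodies with modular face lattices, arXiv:0903.0643.

\bibitem{Mos55} G. D. Mostow, Self-adjoint groups, \emph{Ann. of Math.} 62 (1955).

\bibitem{PT14} A. Papadopoulos, M. Troyanov (eds.), \emph{Handbook of Hilbert geometry}, European Mathematical Society, 2014.

\bibitem{SV14} J. Schillewaert, H. Van Maldeghem, Projective planes over quadratic 2-dimensional algebras, arXiv:1206.3021.

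\bibitem{Tit74} J. Tits, \emph{Buildings of spherical type and finite BN-pairs}, Lecture Notes in Math. 386, Springer, 1974.

\bibitem{Ver14} C. Vernicos, On the Hilbert geometry of convex polytopes, in \cite{PT14}; arXiv:1406.0733.

\bibitem{Ver15} C. Vernicos, On the Hilbert geometry of products, \emph{Bull. Soc. Math. France} 143 (2015).

\bibitem{Zim23} A. Zimmer, A higher rank rigidity theorem for convex real projective manifolds, \emph{Geom. Topol.} 27 (2023); arXiv:2001.05584.

\end{thebibliography}

\end{document}
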